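# The spherically symmetric Einstein–Klein–Gordon system: nonlinear stability of boson stars

Claude

*Autonomous unpublished manuscript*

# 1. Introduction

## 1.1. Self-gravitating massive fields

A Lorentzian metric $\mathbf g$ and a complex scalar field $\phi$ of unit mass solve the Einstein–Klein–Gordon system if, in suitable units,
$$
\mathbf R_{\alpha\beta}=2\operatorname{Re}(\partial_\alpha\phi\,\partial_\beta\bar\phi)+|\phi|^2\mathbf g_{\alpha\beta},\qquad \Box_{\mathbf g}\phi=\phi. \tag{1.1}
$$
This system has localized solutions that never disperse. They are called *boson stars*: the metric is static and the field has the form $e^{i\omega t}f(r)$. Their mass can be arbitrarily small. On the basis of linear analysis and numerical simulation, the nodeless stars of small mass have long been expected to be stable.

We prove this in spherical symmetry. The results are:

1. A criterion: a boson star of any size is nonlinearly orbitally stable, for all time, if the second variation of its mass at fixed charge is coercive.
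2. The verification of this criterion for the nodeless stars of small mass.
3. Global regularity near Minkowski space for data in unweighted Sobolev spaces, a class which contains these stars.

The mass is supercritical at small scales, so it does not by itself prevent the formation of a singularity or of a small black hole. Since the solutions do not decay, the usual route to global regularity is also closed. We use instead two ideas that have analogues in the work of Ionescu and Pausader [IP] on the stability of Minkowski space. The first is to remove the long-range effect of the metric by a correction obtained by integrating along characteristics. The second is to complement the energy with a specially chosen norm that stays bounded uniformly in time.

### 1.1.1. Bondi coordinates and the reduced system

As in Christodoulou [C1], we foliate spacetime by the future light cones of points on the central line, and write
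$$
\mathbf g=-bc\,du^2-2b\,du\,dr+r^2d\sigma_{\mathbb S^2},\qquad u\ge0,\quad r\ge0 .
$$
Here $u$ is proper time at the center. We set
$$
\psi=r\phi,\qquad h=\psi_r,\qquad D=\partial_u-\tfrac c2\,\partial_r,\qquad 1-\frac{2m}r=\frac cb .
$$
Thus $m$ is the Hawking mass, and the integral curves of $D$ are the incoming light rays. The $rr$ and angular components of Einstein's equations give
$$
b=\exp\int_0^r s|\phi_r|^2\,ds,\qquad c=\frac1r\int_0^r b\,(1-|\psi|^2)\,ds. \tag{1.2}
$$
The Klein–Gordon equation takes either of the equivalent forms
$$
2\psi_{ur}=r^{-1}(r^2c\,\phi_r)_r-b\psi,\qquad\quad Dh=F:=\tfrac12\big[c_r(h-\phi)-b\psi\big]. \tag{1.3}
$$
The other Einstein equations follow from the Bianchi identities and the conditions at the center. By a *solution* we mean a solution of (1.2)–(1.3) that is smooth in $(u,r)$ up to $r=0$. The initial data consist of the single free function $\psi_0=\psi(0,\cdot)$.

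## 1.2. The stability theorems

**Definition 1.1.** Let $\mathcal H=\{\psi\in H^1(0,\infty;\mathbb C):\psi(0)=0\}$, viewed as a real Hilbert space with norm
$$
\|\psi\|^2=\int_0^\infty(|\psi'|^2+|\psi|^2)\,dr=\int_0^\infty r^2(|\phi'|^2+|\phi|^2)\,dr,\qquad \phi=\psi/r .
$$
We also define
$$
\|\psi\|_Z=\sup_{a\ge0}\|\psi''\|_{L^2(a,a+1)} .
$$
A function $\psi\in\mathcal H\cap C^\infty([0,\infty))$ is *admissible* if the function $c$ given by (1.2) is positive. Its Bondi mass $M=m(\infty)$ and its charge $Q$ are
$$
M[\psi]=\int_0^\infty\rho\, e^{-B}dr,\qquad Q[\psi]=\operatorname{Im}\int_0^\infty\bar\psi\psi'\,dr, \tag{1.4}
$$
where $\rho=\frac12r^2(|\phi'|^2+|\phi|^2)$ and $B(r)=\int_r^\infty s|\phi'|^2ds$.

**Definition 1.2.** A *star* of frequency $\omega\in\mathbb R$ is an admissible $\psi_*\in H^2(0,\infty)$ such that
$$
r^{-1}(r^2c_*\phi_*')'-b_*\psi_*=2i\omega\, b_*(\infty)\,\psi_*' . \tag{1.5}
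$$
Equivalently, $e^{i\omega b_*(\infty)u}\psi_*(r)$ solves (1.3). A star is a critical point of $M-\omega Q$. Let $\mathcal L(\xi)$ be the quadratic term in the expansion of $(M-\omega Q)[\psi_*+\xi]$; it is the bounded quadratic form on $\mathcal H$ given in (4.2). The star is *coercive* if there is $\gamma>0$ such that
$$
\mathcal L(\xi)\ge\gamma\|\xi\|^2\qquad\text{whenever }\ \xi\perp i\psi_*\ \text{ and }\ Q'[\psi_*]\xi=0 .
$$

**Theorem 1.3.** *Let $\psi_*$ be a coercive star and let $K_0\ge1+\|\psi_*\|_{H^2}$. There are $\delta_0,C>0$ with the following property. Assume that $\psi_0\in\mathcal H\cap C^\infty([0,\infty))$ satisfies*
$$
\|\psi_0\|_{H^2}\le K_0,\qquad \delta:=\|\psi_0-\psi_*\|\le\delta_0 .
$$

*(i) The system (1.2)–(1.3) has a unique solution on $[0,\infty)\times[0,\infty)$ with data $\psi_0$. For every $u\ge0$ there is a phase $\vartheta(u)$ such that*
$$
\|\psi(u)-e^{i\vartheta(u)}\psi_*\|\le C\delta,\qquad \|\psi(u)\|_Z\le C,
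$$
$$
\sup_r|\phi-e^{i\vartheta(u)}\phi_*|\le C\delta^{1/2},\qquad \sup_r\big(|b-b_*|+|c-c_*|\big)\le C\delta .
$$

*(ii) We have $1-2m/r\ge C^{-1}$ everywhere, and there are no trapped spheres. The radial null geodesics are future complete, the curves $r=\mathrm{const}$ have infinite proper length, and future null infinity is complete in the sense of [C3].*

**Theorem 1.4.** *For all sufficiently small $\epsilon>0$ there is a coercive star $\psi_\epsilon=r\phi_\epsilon$ of frequency $1-\epsilon^2$, of the form*
$$
\phi_\epsilon(r)=\epsilon^2e^{ir}A_\epsilon(\epsilon r).
$$
*As $\epsilon\to0$, $A_\epsilon$ converges in $H^2(\mathbb R^3)$ to the ground state of the Choquard equation (5.3), and $M[\psi_\epsilon]\approx\|\psi_\epsilon\|_{H^2}^2\approx\epsilon$. In static coordinates the field is a constant phase times $e^{i\omega t}f(r)$, with $f>0$. These stars are therefore nonlinearly stable in the sense of Theorem 1.3.*

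Minkowski space is the star $\psi_*=0$, $\omega=0$, for which $\mathcal L(\xi)=\frac12\|\xi\|^2$. This gives a third statement, which also applies to real-valued fields.

**Corollary 1.5.** *For every $K_0$ there is $\delta_0>0$ such that all smooth data with $\|\psi_0\|_{H^2}\le K_0$ and $\|\psi_0\|\le\delta_0$ generate global solutions. These satisfy the conclusions of Theorem 1.3 with $\psi_*=0$ and $b_*=c_*=1$.*

By Theorem 1.4, decay is false in this class.

### 1.2.1. Stability of Minkowski space

For the system (1.1) without symmetry, the stability of Minkowski space was proved by LeFloch–Ma [LM1] and Wang [Wa] for data that are Schwarzschild outside a compact set. It was proved for general decaying data by Ionescu–Pausader [IP] and LeFloch–Ma [LM2]. In these works the field is small in weighted norms, and it disperses. As pointed out in [IP], the small boson stars obstruct such theorems in weaker topologies, and the weights are what excludes them.

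In spherical symmetry, global results for the massless field are due to Christodoulou [C1, C2] and Luk–Oh–Yang [LOY]. For massive fields with large data, Dafermos [D] and Kommemi [Ko] proved extension principles away from the center. These do not exclude singularities at the center or the formation of black holes.

### 1.2.2. Boson stars

Boson stars were found numerically by Kaup [Ka] and Ruffini–Bonazzola [RB]; see also [FLP]. Bizoń and Wasserman [BW] proved their existence. Their stability has been studied through linear perturbation theory [GW, LP] and numerical evolution [SS]; see the survey [LiP].

Rigorous orbital stability results are known for Newtonian and semi-relativistic Hartree models [CL, FJL], where gravity is an instantaneous potential. For small steady states of the Einstein–Vlasov system, Hadžić and Rein [HR] proved a coercivity estimate analogous to Theorem 1.4. Holzegel and Smulevici [HS] used the Hawking mass to prove the stability of Schwarzschild–AdS black holes, a problem with no regular center. To our knowledge, Theorems 1.3 and 1.4 are the first nonlinear stability results for boson stars under the Einstein equations.

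### 1.2.3. The scope of the results

The perturbations are spherically symmetric and are prescribed on a complete outgoing light cone, as in [C1, LOY]. They must be small in the energy norm but only bounded in $H^2$. We do not prove asymptotic stability, and we do not discuss nonradial geodesics. For stars that are not small, coercivity is a linear hypothesis that we do not verify.

## 1.3. Main ideas

### 1.3.1. Mass and charge

A massive field carries no charge to null infinity. This parallels the observation in [IP] that the energy of the field remains in the Bondi energy. Hence $Q$ is conserved on the light cones, while $M$ does not increase. We can then use the Lyapunov method of Weinstein [We] and Grillakis–Shatah–Strauss [GSS]. However, $M$ is not defined on all of $\mathcal H$, because of the integral $B(0)$. The method therefore requires a subcritical bound that is uniform in time.

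### 1.3.2. The $Z$-norm

A perturbed star may radiate forever, so we do not try to bound the global $H^2$ norm. The norm $Z$ is only uniformly local. On an outgoing cone it sees mainly the incoming high frequencies, which are the ones that can focus at the center. It plays the role that the $Z$-norm has in [IP], although the two definitions are different.

To control it we follow incoming waves backward in time. High frequencies travel almost at the speed of light, so they come from a region where $r$ is comparable to the elapsed time. Lemma 2.5 makes this precise through a monotonicity formula, in the spirit of the propagation estimates of Sigal–Soffer [SiS] and Graf [Gr]. It requires no decay of the solution.

### 1.3.3. The long-range correction

In this region the coefficients of (1.3), and also the derivative $b_r$, differ from their asymptotic values by $O(1/r)$. This is not integrable in time. In [IP] the corresponding terms are absorbed into phase corrections, which are integrals of the metric along characteristics and are related to optical functions.

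We make an analogous correction in physical space. We use an optical function $v$, and we replace $u$ by the integral $U$ of the effective squared mass along an incoming ray. The equation becomes $\psi_{UV}=-\mathcal K\psi$ with $\mathcal K_V=O(U^{-3/2})$, and this error is integrable.

### 1.3.4. Organization

Section 2 contains the local theory, the main bootstrap proposition, and two lemmas. We prove the $Z$-norm bound in Section 3 and the energy bound in Section 4. The main theorems are proved in Section 5.

# 2. The main construction and preliminary estimates

## 2.1. Basic identities

From (1.2) we obtain
$$
m_r=\frac{r^2}2\Big[\Big(1-\frac{2m}r\Big)|\phi_r|^2+|\phi|^2\Big],\qquad c_r=b\Big(\frac{2m}{r^2}-r|\phi|^2\Big),\qquad bm=\int_0^r b\rho\,ds . \tag{2.1}
$$
The last identity gives the formula (1.4) for $M$. It also gives $0\le m\le\frac12r^2\int_0^r(|\phi_r|^2+|\phi|^2)\,ds$.

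We have $\phi(r)=\int_0^1h(sr)\,ds$ and $\phi_r(r)=\int_0^1s\,h_r(sr)\,ds$. Hence, for any $L>0$ and $p\in\{2,\infty\}$,
$$
\|\phi\|_{L^\infty(0,L)}\le\|h\|_{L^\infty(0,L)},\qquad \|\phi_r\|_{L^p(0,L)}\le\|h_r\|_{L^p(0,L)},\qquad r|\phi_r|^2\le\|h_r\|_{L^2(0,r)}^2 . \tag{2.2}
$$

Since $[\partial_r,D]=-\frac12c_r\partial_r$, equation (1.3) implies
$$
D(r\phi_r)=\tfrac12c_r\,r\phi_r-D\phi-\tfrac12b\psi,\qquad \partial_r(rD\phi)=\tfrac12c\,\phi_r-\tfrac12b\psi . \tag{2.3}
$$
The mass satisfies
$$
b\,Dm=-r^2|D\phi|^2-\tfrac14bc\,r^2|\phi|^2 . \tag{2.4}
$$
Indeed, by (2.1) and (2.3) the two sides have the same $r$-derivative, and both vanish at $r=0$.

Differentiating (1.3) gives
$$
2Dh_r=c_r(2h_r-3\phi_r)+\phi_r\,\partial_r\big[b(1-|\psi|^2)\big]-\partial_r(b\psi).
$$
Therefore, with a constant that depends only on upper bounds for $b$, $|\psi|$ and $|h|$,
$$
|Dh_r|\lesssim\big(1+|c_r|+r|\phi_r|^2\big)\big(1+|h_r|+|\phi_r|\big). \tag{2.5}
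$$

## 2.2. Local theory and null coordinates

**Lemma 2.1.** *Every admissible $\psi_0$ generates a unique maximal solution on $[0,u_{\max})\times[0,\infty)$ for which all the functions $\psi(u)$ are admissible. On compact intervals of $u$ the coefficient $b$ is bounded, and $M[\psi(u)]$ is nonincreasing. Moreover, $u_{\max}=\infty$ if*
$$
\inf_{u,r}\,(1-2m/r)>0\qquad\text{and}\qquad\sup_u\|h(u)\|_{H^1(0,L)}<\infty\ \text{ for every }L .
$$

*Proof.* **Step 1: bounded regions.** This is the argument of [C1], with additional terms coming from the mass. We write
$$
\frac{b_r}b=\frac{|h-\phi|^2}r,\qquad rc_r=b(1-|\psi|^2)-c,\qquad 2F=\frac{(rc_r)(h-\phi)}r-b\psi .
$$
The functions $h-\phi$ and $rc_r$ vanish at $r=0$. Dividing a product of two such functions by $r$ does not lose derivatives. Consequently, on a fixed interval $[0,L]$ and for $k\ge1$,
$$
\|c\|_{C^k}+\|F\|_{C^k}\le C_k(\|h\|_{C^1})\,(1+\|h\|_{C^k}).
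$$
In addition, the maps $h\mapsto c$ and $h\mapsto F$ are Lipschitz for the supremum norm on bounded subsets of $C^1$.

The characteristics leave the domain at $r=0$, where $c=1$, so no boundary condition is needed there. We cut off $c$ and $F$ near $r=L$ and iterate along characteristics. The iterates are bounded in each $C^k$ on a common time interval, and they converge in $C^0$.

The values of $c$ and $F$ at radius $r$ depend only on $h|_{[0,r]}$. We thus obtain a unique smooth solution, for a short time, in the region between the center and any given incoming ray. It can be continued as long as $\|h\|_{C^1}$ stays bounded in that region.

**Step 2: the whole cone.** Let $M_0=M[\psi_0]$ and $R_0=4M_0+1$, and let $\mathcal C$ be the incoming ray that starts at $r=R_0+1$. For some $u_1>0$ the solution exists inside $\mathcal C$ up to time $u_1$, with $c>0$ and $\mathcal C\subset\{r\ge R_0\}$.

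Consider the solution in the larger region bounded by any other incoming ray, for $u\le u_1$. As long as $c>0$, (2.4) gives $m\le M_0$. Then $1-2m/r\ge1/2$ outside $\mathcal C$, so $c$ stays positive. By (2.1), the integral of $r^2(|\phi_r|^2+|\phi|^2)$ over the part of each cone outside $\mathcal C$ is at most $4M_0$. This bounds $b$, $\phi$ and $c_r$ there.

Equation (1.3) is now linear in $h$ with bounded coefficients, so $h$ is bounded. Then (2.5) shows that $h_r$ is bounded. The solution therefore exists up to time $u_1$ in the larger region. The bound on $b$, and hence on $c\le b$, is independent of the region, so these regions exhaust $[0,u_1]\times[0,\infty)$. The same estimates show that each $\psi(u)$ is admissible. The monotonicity of $M$ follows from (2.4).

**Step 3: continuation.** Suppose that the two conditions hold and $u_{\max}<\infty$. By (2.2) and Step 2, the coefficient $c$ is bounded. Hence each set $[0,u_{\max})\times[0,L]$ lies in a region bounded by an incoming ray.

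In that region the first factor in (2.5) is bounded, by (2.1) and (2.2). Gronwall's inequality and (2.2) then bound $\|h_r\|_{L^\infty}$. By Step 1 the solution extends smoothly to $u=u_{\max}$. The limit is admissible, so Step 2 extends it further, which is a contradiction. ∎

We define the optical function $v$ by
$$
Dv=0,\qquad v(0,r)=\int_0^r\frac{b(0,s)}{b(0,\infty)}\,ds .
$$
In the coordinates $(u,v)$ we have $\partial_u=D$ and $\partial_v=\lambda\partial_r$, where $\lambda=1/v_r>0$. We set
$$
w=b\lambda,\qquad \Gamma=\partial_v\log w,\qquad W=\frac w2\Big(1+\frac{2m}{r^3}-|\phi|^2\Big).
$$
The metric is $-2w\,du\,dv+r^2d\sigma_{\mathbb S^2}$. The normalization of $v$ makes $w$ constant on $\{u=0\}$, so $\Gamma=0$ there.

**Lemma 2.2.** *We have*
$$
D\log\lambda=-\tfrac12c_r,\qquad D\psi_v=-W\psi,\qquad D\Gamma=\frac{2mw}{r^3}-2\operatorname{Re}(\bar\phi_v\,D\phi). \tag{2.6}
$$

*Proof.* The first identity follows by differentiating $Dr=-c/2$ in $v$. The second follows from $\psi_v=\lambda h$, (1.3) and (2.1).

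For the third, note that $\partial_v\log b=\lambda r|\phi_r|^2$. Using (2.3) we find
$$
D\partial_v\log b=-2\operatorname{Re}(\bar\phi_vD\phi)-br\operatorname{Re}(\phi\bar\phi_v)+\tfrac\lambda2|\phi_r|^2(rc)_r,\qquad D\partial_v\log\lambda=-\tfrac\lambda2c_{rr}.
$$
By (1.2),
$$
c_{rr}=|\phi_r|^2(rc)_r-2c_r/r-2b|\phi|^2-2br\operatorname{Re}(\phi\bar\phi_r).
$$
We add the two identities and use the formula for $c_r$ in (2.1). ∎

## 2.3. The main bootstrap proposition

Given a star $\psi_*$ and a solution $\psi$, let
$$
d(u)=\min_{\vartheta\in\mathbb R}\|\psi(u)-e^{i\vartheta}\psi_*\| .
$$

**Proposition 2.3.** *Let $\psi_*$ be a coercive star and let $K_0\ge1+\|\psi_*\|_{H^2}$. There are $K\ge K_0$ and $C\ge1$ such that the following holds for all sufficiently small $\delta_1>0$. Assume that $\psi_0$ is admissible, that $\|\psi_0\|_{H^2}\le K_0$, and that*
$$
d(u)\le\delta_1\qquad\text{for }0\le u<u_1, \tag{2.7}
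$$
*where $u_1\le u_{\max}$. Then, for $0\le u<u_1$,*
$$
\|\psi(u)\|_Z\le K \tag{2.8}
$$
*and*
$$
d(u)\le C\,d(0). \tag{2.9}
$$

Coercivity is used only for (2.9).

## 2.4. Two lemmas

The first lemma concerns a single cone. Note that for a star the functions $h_*$, $\phi_*$, $\phi_*'$ and $c_*'$ are bounded, $\phi_*'\in L^2(dr)$, and $b_*\approx c_*\approx1$.

**Lemma 2.4.** *Let $\psi_*$ be a star. There is $\kappa_*>0$ with the following property. Let $0<\ell\le1$, $K\ge1+\|\psi_*\|_{H^2}$ and $1\le L\le\infty$. Let $\psi\in\mathcal H$ be smooth, and assume that*
$$
\|\psi-\psi_*\|\le\delta,\qquad \delta K\le\kappa_*\ell^2,\qquad \|\psi''\|_{L^2(I)}\le K\ \text{ for all unit intervals }I\subset[0,L].
$$
*Then, with constants that depend only on $\psi_*$:*

*(i) On $[0,\infty)$ we have $|b-b_*|+|c-c_*|\lesssim\delta K$, $\ b\approx c\approx1$, and $|\psi|\lesssim1$.*

*(ii) On $[0,L]$ we have $|h-h_*|+|\phi-\phi_*|\lesssim(\delta K)^{1/2}$ and $|h|+|\phi|+r|\phi'|\lesssim1$.*

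*(iii) On $[\ell,L]$ we have $|\phi'|+|c'|\lesssim1$. On $(0,1]$ we have $r|\phi'|^2+|c'|\lesssim K^2$ and $\|\phi'\|_{L^2(0,1)}\le K$.*

*Proof.* Let $\xi=\psi-\psi_*$ and $\eta=\xi/r$. By (2.2) we have $\|\eta'\|_{L^2(0,1)}\le2K$. Therefore
$$
\int_0^\infty r|\eta'|^2dr\le2K\|\xi\|+\|\xi\|^2. \tag{2.10}
$$
Also $\int_0^\infty r|\phi_*'||\eta'|\,dr\lesssim\delta$ and $|\xi|\le\delta$. Part (i) now follows from (1.2).

On a unit interval $I\subset[0,L]$ we have
$$
\|\xi'\|_{L^\infty(I)}^2\lesssim\|\xi'\|_{L^2(I)}\|\xi'\|_{H^1(I)}\lesssim\delta K .
$$
Together with (2.2) and $r\phi'=h-\phi$, this gives (ii).

On $[\ell,L]$, the functions $\phi'=(h-\phi)/r$ and $c'=(b(1-|\psi|^2)-c)/r$ differ from those of the star by $O((\delta K)^{1/2}/\ell)=O(1)$. The bounds on $(0,1]$ follow from (2.1) and (2.2). ∎

The second lemma is the linear estimate on which the proof rests. In the application, $U$ and $V$ increase toward the past.

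**Lemma 2.5.** *Let $1\le U_0\le U_1$. Let $\psi$ be a smooth solution of*
$$
\psi_{UV}=-\mathcal K\psi\qquad\text{in }\ \{U_0\le U\le U_1,\ 0\le V\le U/2\},
$$
*where $\mathcal K$ is real, $\mathcal K(U,0)=1$ and $|\mathcal K_V|\le C_0U^{-3/2}$. Set*
$$
\mathcal E=\sup_U\int_0^{U/2}(|\psi|^2+|\psi_V|^2)\,dV+\int_{U_0}^{U_1}|\psi(U,0)|^2dU .
$$
*Then, with a constant that depends only on $C_0$,*
$$
\int_0^{U_0/4}|\psi_{VV}(U_0,V)|^2dV\lesssim\mathcal E+\int_0^{U_1/2}|\psi_{VV}(U_1,V)|^2dV .
$$

*Proof.* Let $\theta=V/U$. Fix a smooth nonincreasing function $\chi$ that equals $1$ on $[0,1/4]$ and vanishes near $[1/2,\infty)$. Set
$$
\zeta=-\chi'\ge0,\qquad \kappa(\theta)=\int_\theta^\infty\frac{\zeta(s)}s\,ds\in[0,4],
$$
$$
X(U)=\int_0^\infty\chi(\theta)|\psi_{VV}|^2dV,\qquad Y(U)=\int_0^\infty\kappa(\theta)|\psi_V|^2dV .
$$
The equation gives
$$
\partial_U|\psi_{VV}|^2+\partial_V(\mathcal K|\psi_V|^2)=\mathcal K_V\big(|\psi_V|^2-2\operatorname{Re}(\bar\psi\psi_{VV})\big),
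$$
$$
\partial_U|\psi_V|^2+\partial_V(\mathcal K|\psi|^2)=\mathcal K_V|\psi|^2 .
$$
We multiply by $\chi(\theta)$ and $\kappa(\theta)$ respectively, and integrate in $V$. Since $|\mathcal K-1|\lesssim U^{-1/2}$, we get
$$
X'=\int_0^\infty\frac{\zeta(\theta)}U\big(\theta|\psi_{VV}|^2-|\psi_V|^2\big)dV+|\psi_V(U,0)|^2+O\big(U^{-3/2}(\mathcal E+X)\big),
$$
$$
Y'=\int_0^\infty\frac{\zeta(\theta)}U\big(|\psi_V|^2-\theta^{-1}|\psi|^2\big)dV+\kappa(0)|\psi(U,0)|^2+O\big(U^{-3/2}\mathcal E\big).
$$
Neither bulk term has a sign, and the factor $1/U$ is not integrable. Their difference, however, is a square up to a derivative:
$$
\theta|\psi_{VV}|^2-2|\psi_V|^2+\theta^{-1}|\psi|^2=\theta\,\big|\psi_{VV}+\theta^{-1}\psi\big|^2-\partial_V^2|\psi|^2 .
$$
After two integrations by parts, the last term contributes $O(U^{-3}\mathcal E)$.

Let $H=X-Y+5\mathcal E$, so that $H\ge X+\mathcal E$. We have shown that
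$$
H'\ge-4|\psi(U,0)|^2-CU^{-3/2}H .
$$
Gronwall's inequality gives $H(U_0)\lesssim H(U_1)+\mathcal E$, which proves the lemma. ∎

# 3. Improved $Z$-norm bounds

In this section we prove (2.8). Implicit constants depend only on $\psi_*$ and $K_0$. In particular, they do not depend on $K$. We choose $K\ge2K_0$ at the end, and then take
$$
\ell=K^{-6},\qquad \delta_1K\le\kappa_*\ell^2 . \tag{3.1}
$$

Fix $u_2<u_1$. Let $v_*$ be any number so large that $r(u_2,v_*)\ge R$, where $R$ is the constant fixed in Section 3.2. For $u\le u_2$, let $N(u)$ be the supremum of $\|h_r(u)\|_{L^2(I)}$ over the unit intervals $I\subset[0,r(u,v_*)]$.

The function $N$ is continuous and $N(0)\le K/2$. It is therefore enough to show that, for any $u'\le u_2$,
$$
N\le K\ \text{ on }[0,u']\qquad\Longrightarrow\qquad N\le K/2\ \text{ on }[0,u']. \tag{3.2}
$$
The bound (2.8) then follows by letting $v_*\to\infty$ and $u_2\to u_1$.

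We assume the hypothesis of (3.2) and work in the region $\{u\le u',\ v\le v_*\}$. After a phase rotation, Lemma 2.4 applies on each cone with $L=r(u,v_*)$.

## 3.1. Estimates along incoming rays

Since $c\approx1$, we have $du\approx-dr$ along incoming rays. By (2.4), on each such ray
$$
\int r^2\big(|D\phi|^2+|\phi|^2\big)\,du\lesssim M[\psi_0]\lesssim1 . \tag{3.3}
$$
By (2.1) and (3.3), the integral of $|c_r|\,du$ over the part of a ray where the radius exceeds $r\ge1$ is $O(1/r)$. By Lemma 2.4(iii), the integral over the part where the radius is at most $1$ is $O(1+\ell K^2)=O(1)$.

On the initial cone, $\lambda=\exp\int_r^\infty s|\phi_r|^2ds$. The first identity in (2.6) therefore gives
$$
\lambda\approx1\ \text{ everywhere},\qquad \lambda=1+O(1/r)\ \text{ for }r\ge1 . \tag{3.4}
$$

For $r\ge1$, Lemma 2.4 gives $|\phi|+|\phi_v|\lesssim1/r$. We integrate the third identity in (2.6) from $u=0$, where $\Gamma=0$. The radius is larger at earlier points of the ray, so (3.3) and the Cauchy–Schwarz inequality give
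$$
|\Gamma|\lesssim\int_r^\infty\frac{ds}{s^3}+\Big(\int_r^\infty\frac{ds}{s^4}\Big)^{1/2}\lesssim r^{-3/2}\qquad\text{for }r\ge1 . \tag{3.5}
$$

Next, $\psi_{vv}=\lambda^2h_r+\lambda_vh$, where $\lambda_v/\lambda=\Gamma-\lambda r|\phi_r|^2=O(1)$ for $r\ge1$. Also $\|h(u)\|_{L^2}\lesssim1$, by (2.7). Hence, on any segment of a cone contained in $\{r\ge1\}$,
$$
1+\|\psi_{vv}\|_{L^2(dv)}\approx1+\|h_r\|_{L^2(dr)} . \tag{3.6}
$$

## 3.2. Renormalization and the exterior region

For $r\ge1$ we have $m+|m_v|\lesssim1$ and $|\phi|^2+|\phi||\phi_v|\lesssim r^{-2}$. Moreover,
$$
\frac{2W}c=\frac{\lambda}{1-2m/r}\Big(1+\frac{2m}{r^3}-|\phi|^2\Big).
$$
By (3.4) and (3.5), we can fix $R\ge10$, depending only on $\psi_*$ and $K_0$, such that for $r\ge R/4$
$$
|\lambda-1|\le\tfrac1{10},\qquad \Big|\frac c{2W}-1\Big|\le\tfrac1{10},\qquad |\partial_v\log W|\lesssim r^{-3/2}. \tag{3.7}
$$

Let $(u_0,v_0)$ be a point with $r_0:=r(u_0,v_0)\ge R$. For $0\le u\le u_0$ we define the corrected variables
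$$
U=r_0+\int_u^{u_0}W(\tilde u,v_0)\,d\tilde u,\qquad V=v_0-v . \tag{3.8}
$$
Since $Dr=-c/2$, (3.7) gives $r(u,v_0)\ge0.9\,U$. Since $\lambda\le1.1$, it follows that $r\ge U/3$ throughout the region $0\le V\le U/2$. Thus (3.7) holds in that region.

By (2.6),
$$
\psi_{UV}=-\mathcal K\psi,\qquad \mathcal K=\frac{W(u,v)}{W(u,v_0)} .
$$
Clearly $\mathcal K=1$ on $\{V=0\}$. By (3.7) we have $|\partial_V\log\mathcal K|\lesssim U^{-3/2}$. Hence $\mathcal K\approx1$ and $|\mathcal K_V|\lesssim U^{-3/2}$.

We apply Lemma 2.5 with $U_0=r_0$ and with $U_1$ the value of $U$ on the initial cone. We have $\mathcal E\lesssim1$ by (2.7), (3.3) and (3.4). The term on the initial cone is $O(1)$ by (3.6) and the assumption $\|\psi_0\|_{H^2}\le K_0$. Using (3.6) once more, we conclude that
$$
\|h_r(u_0)\|_{L^2(r_0-1,\,r_0)}\lesssim1\qquad\text{for }u_0\le u'\text{ and }R\le r_0\le r(u_0,v_*). \tag{3.9}
$$

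## 3.3. The interior region

Fix $u_0\le u'$. Let $J$ be the interval of values of $v$ on the segment $\{u=u_0,\ 0\le r\le R\}$. By (3.4), $|J|\lesssim1$.

Since $c\approx1$, there is a constant $\tau$ such that every incoming ray loses at least $R$ in radius over a time interval of length $\tau$. Let $u_-=\max(0,u_0-\tau)$. Using (3.9) if $u_->0$, and the initial bound if $u_-=0$, we obtain
$$
\|h_r(u_-,\cdot)\|_{L^2(J,\,dv)}\lesssim1 .
$$

By (2.5) and Lemma 2.4,
$$
|Dh_r|\lesssim1+|h_r|+G,\qquad G:=\mathbf 1_{\{r\le\ell\}}K^2\big(1+|h_r|+|\phi_r|\big).
$$
On each cone $\|G\|_{L^2(dv)}\lesssim K^3$. Each incoming ray spends a time $O(\ell)$ in $\{r\le\ell\}$. Gronwall's inequality along the rays and the Cauchy–Schwarz inequality give, for $v\in J$,
$$
|h_r(u_0,v)|\lesssim1+|h_r(u_-,v)|+\ell^{1/2}\Big(\int_{u_-}^{u_0}G^2du\Big)^{1/2}.
$$
Taking the $L^2(J)$ norm and recalling (3.1), we find
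$$
\|h_r(u_0)\|_{L^2(0,R)}\lesssim1+\ell^{1/2}K^3\lesssim1 . \tag{3.10}
$$

Together, (3.9) and (3.10) give $N\le C_1$ on $[0,u']$, where $C_1$ does not depend on $K$. The choice $K=2\max(C_1,K_0)$ proves (3.2), and hence (2.8).

# 4. Improved energy bounds

In this section we prove (2.9). Implicit constants may now depend on $K$.

## 4.1. The charge and the mass

**Lemma 4.1.** *For the solution of Lemma 2.1, $Q[\psi(u)]$ is constant. For any star, the function $d(u)$ is lower semicontinuous and right-continuous.*

*Proof.* Since $W$ is real, (2.6) gives, in the coordinates $(u,v)$,
$$
\partial_u\operatorname{Im}(\bar\psi\psi_v)+\partial_v\operatorname{Im}(\bar\psi\psi_u)=0 .
$$
There is no flux through the center, where $\psi=0$.

Fix $u_2<u_{\max}$. On the set $\{u\le u_2,\ r\ge R_0\}$, the proof of Lemma 2.1 shows that $b\approx c\approx1$ and that $c_r$ and $\int|\psi|^2dr$ are bounded, with constants depending on the solution and on $u_2$. Thus $\lambda\approx1$ for large $v$, and $\psi$ is square integrable in $(u,v)$.

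There is therefore a sequence $v_j\to\infty$ such that $\int_0^{u_2}|\psi(u,v_j)|^2du\to0$. By (2.4) and $D\psi=rD\phi-c\phi/2$, the integrals $\int_0^{u_2}|D\psi(u,v_j)|^2du$ stay bounded. The flux of charge through $\{v=v_j\}$ thus tends to zero, and $Q$ is constant.

As $u\to u_0$, we have $\psi(u)\to\psi(u_0)$ in $C^1_{\rm loc}$. Fatou's lemma gives the lower semicontinuity of $d$. For $u\ge u_0$ and $L\ge R_0$, (2.1) and the monotonicity of $M$ give
$$
\int_L^\infty r^2(|\phi_r|^2+|\phi|^2)(u,r)\,dr\le4\big(M[\psi(u_0)]-m(u,L)\big).
$$
As $u\downarrow u_0$ the right side tends to $4(M[\psi(u_0)]-m(u_0,L))$, which is small for large $L$. Hence $\psi(u)\to\psi(u_0)$ in $\mathcal H$. ∎

## 4.2. Expansion around the star

Let $\psi=\psi_*+\xi$ and $\eta=\xi/r$. We write the functions in (1.4) as
$$
\rho=\rho_0+\rho_1+\rho_2,\qquad B=B_0+B_1+B_2,
$$
where the index is the degree of homogeneity in $\xi$.

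Note that $e^{-B_0}=b_*/b_*(\infty)$. Fubini's theorem and (2.1) give
$$
M'[\psi_*]\xi=\int_0^\infty e^{-B_0}(\rho_1-\rho_0B_1)\,dr=\frac1{b_*(\infty)}\operatorname{Re}\int_0^\infty r^2\big(c_*\bar\phi_*'\eta'+b_*\bar\phi_*\eta\big)\,dr . \tag{4.1}
$$
Also $Q'[\psi_*]\xi=2\operatorname{Im}\int\bar\xi\psi_*'\,dr$. Thus (1.5) is exactly the equation $M'[\psi_*]=\omega Q'[\psi_*]$. The quadratic term of $M-\omega Q$ is
$$
\mathcal L(\xi)=\int_0^\infty e^{-B_0}\Big[\rho_2-\rho_1B_1+\rho_0\big(\tfrac12B_1^2-B_2\big)\Big]dr-\omega Q[\xi]. \tag{4.2}
$$

**Lemma 4.2.** *The form $\mathcal L$ is bounded on $\mathcal H$. If $\|\xi\|\le1$ and $\|\xi\|_Z\le2K$, then*
$$
(M-\omega Q)[\psi_*+\xi]=(M-\omega Q)[\psi_*]+\mathcal L(\xi)+O(\|\xi\|^3).
$$

*Proof.* Let $n=\|\xi\|$. By the Cauchy–Schwarz inequality and the boundedness of $\phi_*$ and $\phi_*'$,
$$
\int_0^r\rho_0\lesssim\min(r,1),\qquad \int_0^r|\rho_1|\lesssim n\min(r,1),\qquad \int_0^\infty\rho_2=\frac{n^2}2,\qquad |B_1|\lesssim n .
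$$
Since $B_2(r)=\int_r^\infty s|\eta'|^2ds$, Fubini's theorem gives
$$
\int_0^\infty\rho_0B_2\lesssim n^2,\qquad \int_0^\infty|\rho_1|B_2\lesssim n^3 .
$$
In particular, $\mathcal L$ is bounded.

The $Z$-norm bound enters only through (2.10), which gives $0\le B_2\lesssim n$. Hence
$$
e^{-B_1-B_2}=1-B_1-B_2+\tfrac12B_1^2+O(nB_2+n^3).
$$
We multiply by $(\rho_0+\rho_1+\rho_2)e^{-B_0}$ and integrate. By the bounds above, all the terms that do not appear in $M[\psi_*]$, (4.1) or (4.2) are $O(n^3)$. The functional $Q$ is exactly quadratic. ∎

## 4.3. The Lyapunov functional

The form $\mathcal L$ is bounded, and it is coercive on the kernel of $Q'[\psi_*]$ within $\{i\psi_*\}^\perp$. Hence there are $\mu\ge0$ and $\gamma'>0$ such that
$$
\mathcal L(\xi)+\mu\big(Q'[\psi_*]\xi\big)^2\ge\gamma'\|\xi\|^2\qquad\text{for all }\xi\perp i\psi_* .
$$
Define
$$
\Lambda[\psi]=M[\psi]-\omega Q[\psi]+\mu\big(Q[\psi]-Q[\psi_*]\big)^2 .
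$$
This functional is invariant under phase rotations. By Lemmas 2.1 and 4.1, it is nonincreasing along the solution.

For $u<u_1$, write $e^{-i\vartheta}\psi(u)=\psi_*+\xi$, where $\vartheta$ realizes the minimum in $d(u)$. Then $\xi\perp i\psi_*$ and $\|\xi\|=d(u)$. By (2.8), $\|\xi\|_Z\le2K$. Lemma 4.2 gives
$$
\gamma'd(u)^2-Cd(u)^3\le\Lambda[\psi(u)]-\Lambda[\psi_*]\le\Lambda[\psi_0]-\Lambda[\psi_*]\le Cd(0)^2 .
$$
If $\delta_1$ is small enough, this implies (2.9). The proof of Proposition 2.3 is complete.

# 5. The main theorems

## 5.1. Global regularity and orbital stability

*Proof of Theorem 1.3.* Take $K$, $C$ and $\delta_1$ from Proposition 2.3, and set $\delta_0=\delta_1/(2C)$. By Lemma 2.4 the data are admissible, so Lemma 2.1 provides a maximal solution.

Let $u_1\le u_{\max}$ be the largest number such that $d\le\delta_1$ on $[0,u_1)$. It is positive, since $d$ is right-continuous. By Proposition 2.3, $d\le C\delta\le\delta_1/2$ on $[0,u_1)$.

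Suppose that $u_1<u_{\max}$. Lower semicontinuity gives $d(u_1)\le\delta_1/2$, and then right-continuity contradicts the choice of $u_1$. Thus $u_1=u_{\max}$, and (2.8) and (2.9) hold on $[0,u_{\max})$.

Lemma 2.4, with $L=\infty$, now gives the pointwise bounds in (i) and shows that $1-2m/r\gtrsim1$. The continuation criterion of Lemma 2.1 is satisfied, so $u_{\max}=\infty$.

For (ii), we have $b\approx c\approx1$, and also $w\approx1$ by (3.4). The curves $r=\mathrm{const}$ have proper time $\int(bc)^{1/2}du=\infty$. On outgoing rays $\int b\,dr$ is an affine parameter, so these rays are complete. Every incoming ray reaches the center and continues as an outgoing ray.

On incoming rays $\int w\,du$ is an affine parameter, normalized uniformly on the initial cone. The incoming ray that starts at radius $r$ has affine length $\gtrsim r$, which tends to infinity with $r$. This is the completeness of null infinity. ∎

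## 5.2. The stars of small mass

*Proof of Theorem 1.4.* **Step 1: rescaling.** Let $\phi(r)=\epsilon^2e^{ir}A(y)$ with $y=\epsilon r$. We regard $A$ as a radial function on $\mathbb R^3$, and write
$$
\langle A,\tilde A\rangle=\operatorname{Re}\int_0^\infty y^2\bar A\tilde A\,dy,\qquad \nabla_\epsilon=i+\epsilon\partial_y .
$$
For fixed $\epsilon$, the norms $\|\psi\|$ and $\|\psi\|_{H^2}$ are equivalent to the $H^1(\mathbb R^3)$ and $H^2(\mathbb R^3)$ norms of $A$. Define
$$
\sigma=\tfrac12\big(|\nabla_\epsilon A|^2+|A|^2\big),\qquad P=\int_y^\infty z|\nabla_\epsilon A|^2dz,
$$
$$
\beta=\frac{1-e^{-\epsilon^2P}}{\epsilon^2},\qquad \alpha=\beta+\frac2y\int_0^yz^2\sigma e^{-\epsilon^2P}dz,
$$
with $\beta=P$ when $\epsilon=0$. Then $b/b(\infty)=1-\epsilon^2\beta$ and $c/b(\infty)=1-\epsilon^2\alpha$.

With $\omega=1-\epsilon^2$, (1.4) gives
$$
S_\epsilon[A]:=\epsilon^{-3}(M-\omega Q)=\int_0^\infty y^2\Big(\tfrac12|A'|^2+|A|^2+\epsilon\operatorname{Im}(\bar AA')-\beta\sigma\Big)dy . \tag{5.1}
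$$
By (4.1), the gradient of $S_\epsilon$ is
$$
E(\epsilon,A)=-\Delta A+2A-2i\epsilon\Big(A'+\frac Ay\Big)+\Big(i+\epsilon\partial_y+\frac{2\epsilon}y\Big)(\alpha\nabla_\epsilon A)-\beta A . \tag{5.2}
$$

For radial $A$, Hardy's inequality gives
$$
\int_0^\infty(1+y^2)(|A|^2+|A'|^2)\,dy+\sup_y\,y|A|^2\lesssim\|A\|_{H^2}^2 .
$$
Moreover,
$$
\alpha'=y|A|^2e^{-\epsilon^2P}-\frac2{y^2}\int_0^yz^2\sigma e^{-\epsilon^2P}dz .
$$
It follows that $P$, $\beta$, $\alpha$ and $\alpha'$ are smooth functions of $(\epsilon,A)\in\mathbb R\times H^2_{\rm rad}$ with values in $L^\infty$. The functions $A/y$, $A'/y$ and $A''$ belong to $L^2(\mathbb R^3)$. Hence $E:\mathbb R\times H^2_{\rm rad}\to L^2_{\rm rad}$ is smooth.

**Step 2: the limit problem.** By Newton's theorem, $E(0,A)=0$ is the Choquard equation
$$
-\Delta A+2A-\frac1{2\pi}\big(|x|^{-1}*|A|^2\big)A=0 . \tag{5.3}
$$
We use two known results, stated here in our normalization.

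* (Lieb [Li]) Equation (5.3) has a positive, radial, smooth, exponentially decaying solution $A_0$, which minimizes $S_0$ among functions with the same $L^2$ norm.
* (Lenzmann [Le]) Let
$$
L_-=-\Delta+2-\frac1{2\pi}|x|^{-1}*A_0^2,\qquad L_+Y=L_-Y-\frac1\pi A_0\,\big(|x|^{-1}*(A_0Y)\big).
$$
The kernel of $L_+$ is spanned by the derivatives $\partial_{x_j}A_0$. In particular, it contains no nonzero radial function.

The derivative of $E(0,\cdot)$ at $A_0$ is $Y_1+iY_2\mapsto L_+Y_1+iL_-Y_2$. Both operators are relatively compact perturbations of $-\Delta+2$. Since $A_0>0$, the operator $L_-$ is nonnegative, and its kernel is spanned by $A_0$.

By minimality, $L_+\ge0$ on the radial functions orthogonal to $A_0$. If it were not strictly positive there, we would have $L_+Y=kA_0$ for some $k\in\mathbb R$ and some nonzero $Y\perp A_0$. By scaling,
$$
L_+(2A_0+yA_0')=-4A_0,
$$
so $Y$ would be a multiple of $2A_0+yA_0'$. This is impossible, because $\langle2A_0+yA_0',A_0\rangle=\frac12\langle A_0,A_0\rangle\neq0$. We conclude that, for real radial $Y_1,Y_2\perp A_0$,
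$$
\langle L_+Y_1,Y_1\rangle+\langle L_-Y_2,Y_2\rangle\gtrsim\|Y_1\|_{H^1}^2+\|Y_2\|_{H^1}^2 . \tag{5.4}
$$

**Step 3: existence.** We solve
$$
E(\epsilon,A)=s\,iA_0,\qquad \langle A,iA_0\rangle=0
$$
for $(A,s)\in H^2_{\rm rad}\times\mathbb R$ near $(A_0,0)$. By Step 2 the linearization at $\epsilon=0$ is an isomorphism. The implicit function theorem gives a solution $(A_\epsilon,s_\epsilon)$, with $A_\epsilon\to A_0$ in $H^2$.

Phase invariance of $S_\epsilon$ gives $\langle E(\epsilon,A),iA\rangle=0$. Hence $s_\epsilon\langle A_0,A_\epsilon\rangle=0$, so $s_\epsilon=0$. The corresponding function $\psi_\epsilon\in H^2$ solves (1.5), and $c/b=1+O(\epsilon^2)>0$.

In the second form of (1.3), equation (1.5) reads
$$
\tfrac c2\,h'=i\omega b(\infty)h-F .
$$
By (2.1) and (2.2), $F$ is continuous on $[0,\infty)$, so $h\in C^1$. If $h\in C^k$ then $c,F\in C^k$, as in Lemma 2.1, and so $h\in C^{k+1}$. Thus $\psi_\epsilon$ is smooth, and it is a star. The estimates $M[\psi_\epsilon]\approx\|\psi_\epsilon\|_{H^2}^2\approx\epsilon$ follow from the scaling.

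**Step 4: coercivity.** Let $\xi$ correspond to a perturbation $Y$ of $A$. Split $\sigma$ and $P$, evaluated at $A+Y$, according to their degree in $Y$. By (5.1),
$$
\epsilon^{-3}\mathcal L(\xi)=\int_0^\infty y^2\Big\{\tfrac12|Y'|^2+|Y|^2+\epsilon\operatorname{Im}(\bar YY')-\beta\sigma_2-e^{-\epsilon^2P_0}\Big[\sigma_1P_1+\sigma_0P_2-\tfrac{\epsilon^2}2\sigma_0P_1^2\Big]\Big\}dy .
$$
As in Lemma 4.2, we have the multilinear bounds
$$
\int y^2|\sigma_1|\,dy+\|P_1\|_{L^\infty}\lesssim\|A\|_{H^2}\|Y\|_{H^1},\qquad \int y^2\sigma_2\,dy\lesssim\|Y\|_{H^1}^2,
$$
$$
\int y^2\sigma_0P_2\,dy\lesssim\|A\|_{H^2}^2\|Y\|_{H^1}^2 .
$$
Therefore this quadratic form depends continuously on $(\epsilon,A)\in\mathbb R\times H^2_{\rm rad}$, in the norm of quadratic forms on $H^1_{\rm rad}$. At $(0,A_0)$ it is one half of the left side of (5.4).

After division by $\epsilon$, the two constraints in Definition 1.2 read
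$$
\langle\nabla_\epsilon Y,i\nabla_\epsilon A_\epsilon\rangle+\langle Y,iA_\epsilon\rangle=0,\qquad 2\big\langle A_\epsilon-i\epsilon(A_\epsilon'+A_\epsilon/y),Y\big\rangle=0 .
$$
As $\epsilon\to0$, these linear functionals converge in the dual of $H^1_{\rm rad}$ to $2\langle Y,iA_0\rangle$ and $2\langle Y,A_0\rangle$. The inequality (5.4) is stable under small perturbations of the form and of the constraints. Hence $\psi_\epsilon$ is coercive for small $\epsilon$.

**Step 5: the static form.** Let
$$
r_*=b(\infty)\int_0^r\frac{ds}c,\qquad t=b(\infty)u+r_*,\qquad f=e^{-i\omega r_*}\phi_\epsilon .
$$
In the coordinates $(t,r)$ the metric is static and the field is $e^{i\omega t}f(r)$. By (1.5), the function $\tilde f(y)=f(y/\epsilon)$ belongs to $H^1(\mathbb R^3)$ and is annihilated by the real operator
$$
-\operatorname{div}\big((1-\epsilon^2\alpha)\nabla\big)+\epsilon^{-2}\Big(1-\epsilon^2\beta-\frac{(1-\epsilon^2)^2}{1-\epsilon^2\alpha}\Big).
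$$
As $\epsilon\to0$, this operator converges to $L_-$ in the norm of quadratic forms on $H^1$. By the min-max principle, its spectrum below a fixed positive constant consists of a single simple eigenvalue. Thus $\tilde f$ is its ground state, and $f$ is positive up to a constant phase. ∎
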